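\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\A}{{\bf A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf On the Siegel-Weil Theorem for Universal Torsors and Manin's Conjecture for Non-Split Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

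\section{Introduction}

The counting formula (\ref{HL}) below is an analogue for universal torsors of the Siegel-Weil theorem that Garland and Zhu \cite{GZ} proved for certain non-reductive groups. We use it to prove Manin's conjecture, with Peyre's constant, for spherical varieties of an arbitrary reductive group over an arbitrary number field, under one connectedness hypothesis. It also applies to many varieties that are not spherical.

We first recall the Siegel-Weil theorem for comparison. Let $F$ be a number field with adele ring $\A$. For an $F$-group $J$ put $[J]=J(F)\backslash J(\A)$. All groups act on the right. Suppose that $J$ acts on a vector space and that $s$ is an invariant polynomial map. A Siegel-Weil formula has the shape
\begin{equation}\label{SW}
\int_{[J]}\sum_{x} f(xg)\,dg=\sum_{t}\int f\,d\mu_t ,
\end{equation}
where $x$ and $t$ run over rational points and $\mu_t$ is the gauge measure on the regular part of the adelic fibre $s^{-1}(t)$. In the basic case of Weil \cite{We}, $J$ is an orthogonal group and $s$ is the Gram matrix. In \cite{GZ}, $J$ is an orthogonal group over a truncated polynomial ring. The proof there regards both sides as positive measures. It matches rational orbits with fibres, and concludes by a uniqueness theorem for positive measures that are invariant under the rational points of a non-reductive group (\cite{GZ}, Theorems 4.7, 5.8 and 7.2).

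Our proof has a similar outline and applies to the following varieties. Let $G$ be a connected reductive $F$-group and $P$ a minimal parabolic $F$-subgroup.

\begin{defn}
A smooth, projective, geometrically integral $G$-variety $X$ of positive dimension is of connected type if $P$ has an open orbit $Y$ in $X$, the set $Y(F)$ is not empty, and the stabilizers in $P$ of the points of $Y$ are connected.
\end{defn}

Varieties with an open $P$-orbit are called $F$-spherical \cite{KK}. We shall impose one of two further conditions.

\medskip
\noindent (a) Over $\bar F$, a Borel subgroup has an open orbit in $X$ with connected stabilizers.

\noindent (b) The stabilizer in $G$ of a point of $Y$ has a non-trivial unipotent element in its image in each simple factor of the adjoint group of $G_{\bar F}$.
\medskip

\noindent Condition (a) says that $X$ is spherical and its weight lattice is saturated. It implies the connectedness required in Definition 1.1 (Lemma \ref{geom}). Condition (b) allows varieties of any complexity. For instance, if $G$ is anisotropic then $P=G$, and $Y$ can be any homogeneous space with a rational point whose stabilizer is connected and satisfies (b).

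Let $\hgt$ be the height defined by an adelic metric on $-K_X$, and let $\tau$ be the corresponding Tamagawa measure on $X(\A)$ \cite{Pe}. Let $r$ be the rank of $\Pic X$ and $\beta(X)=\#H^1(F,\Pic\bar X)$. Define $\alpha(X)$ by
\[ \vol\{h\in {\rm Hom}(\Pic X,\R):\ h\geq0\ \hbox{on effective classes},\ h(-K_X)\leq 1\}=\alpha(X)/r . \]
Write $X(\A)^{\Br}$ for the Brauer-Manin set and $X^\circ$ for the open $G$-orbit.

\begin{theorem}\label{manin}
Let $X$ be of connected type and satisfy (a) or (b). As $T\to\infty$,
\begin{equation}\label{MP}
\#\{x\in X^\circ(F):\hgt(x)\leq T\}\sim\alpha(X)\beta(X)\,\tau(X(\A)^{\Br})\,T(\log T)^{r-1}.
\end{equation}
These points are equidistributed in $X(\A)^{\Br}$ with respect to $\tau$. The same holds with $X^\circ$ replaced by any dense open subset of $X^\circ$.
\end{theorem}

Formula (\ref{MP}) is the conjecture of Manin \cite{FMT}, with the constant of Peyre \cite{Pe} and Batyrev-Tschinkel \cite{BT}. We deduce it from a statement on a universal torsor $\pi:Z\to X$ under the N\'eron-Severi torus $N$. Put $Z^\circ=\pi^{-1}(Y)$. Let $dz$ be the Tamagawa measure on $Z(\A)$, and let $\kappa$ be the character by which $N$ scales it. For $n\in N(\A)$ and $f\in C_c(Z(\A))$ define
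\begin{equation}\label{theta}
\theta_n(f)=|\kappa(n)|^{-1}\sum_{z\in Z^\circ(F)}f(zn^{-1}).
\end{equation}
We prove (Theorem \ref{main}) that
\begin{equation}\label{HL}
\theta_n(f)\longrightarrow\int_{Z(\A)}f\,dz
\end{equation}
when $n$ dilates the equations of all the components of $Z\setminus Z^\circ$ by factors tending to infinity. No relation between these factors is needed.

These equations play the role of $s$ in (\ref{SW}). The role of $J$ is played by the group $P'=[L,L]U$, where $P=LU$ is a Levi decomposition. The quotient $[P']$ is compact, and a formula of type (\ref{SW}) gives (\ref{HL}) on average over $[P']$. A uniqueness theorem then removes the average.

Here is an explicit example. Let $K$ be a quadratic field and $m\geq2$. For a non-zero Hermitian matrix $x$ over $K$, let $\|x\|$ be the Euclidean norm of a primitive integral matrix on the line $\Q x$. The closure of the set of points $(x,\wedge^2x,\dots,\wedge^{m-1}x)$, with $x$ non-degenerate of size $m$, is a form of the wonderful compactification of $PGL_m$. It satisfies (a) for $G=\Res_{K/\Q}GL_m$. Theorem \ref{manin} gives
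\[ \#\Big\{\Q x:\ \det x\ne0,\ \ \|x\|\,\|\wedge^{m-1}x\|\prod_{k=1}^{m-1}\|\wedge^kx\|^2\leq T\Big\}\sim c\,T(\log T)^{m-2}, \]
with $c>0$ as in (\ref{MP}). For even $m$ these lines form infinitely many $G(\Q)$-orbits.

Other cases of (a) are the smooth projective equivariant compactifications of a connected reductive group under two-sided translation, of $U_{p+q}/(U_p\times U_q)$, and of $(U_m\times U_{m+1})/U_m$. The Stiefel varieties $SO(q)/SO(q')$, with $q$ anisotropic and $\dim q'\geq3$, satisfy (b).

Among spherical varieties, the conjecture was proved for flag varieties \cite{FMT}, toric varieties \cite{BT}, toric bundles over flag varieties \cite{ST}, and wonderful compactifications of adjoint groups \cite{STT}, \cite{GMO}. Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG} treated a class of split spherical varieties of semisimple rank one over $\Q$.

The closest earlier work is that of Gorodnik and Oh \cite{GO}, who also use Ratner's theorem, following the counting method of \cite{DRS} and \cite{EMS}; see also \cite{Ya}. They assume that $G$ is semisimple, that the stabilizer is semisimple and maximal connected, and that there are finitely many rational orbits. None of these assumptions is made here. Our summation over rational orbits rests on Borovoi and Rudnick \cite{BR}, and the passage from (\ref{HL}) to (\ref{MP}) follows Salberger \cite{Sal} and Peyre \cite{Pe2}.

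Some connectedness hypothesis is necessary if no thin set is removed, as Le Rudulier's Hilbert schemes of two points show \cite{LR}. We do not treat disconnected stabilizers, and we obtain no error term.

The sections are arranged as follows. In \S2 we study the structure of $Z$. In \S3 we evaluate the sum of the gauge measures, and in \S4 we compare it with the average of $\theta_n$. In \S5 we study the orbits of $P(\A)$ and show that limits of $\theta_n$ give no mass to subvarieties. In \S6 we prove the uniqueness theorem and (\ref{HL}). Theorem \ref{manin} is deduced in \S7. Conditions (a) and (b) are not used before \S6.

\section{The structure of universal torsors}

From now on $X$ is of connected type. A bar denotes extension of scalars to $\bar F$, and $\hat J$ is the character group of $\bar J$. Since $\bar X$ is unirational, $\Pic\bar X$ is a lattice. Since $\bar X$ is a smooth compactification of a homogeneous space with connected stabilizer, $\Br\bar X=0$ \cite{BDH}.

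\begin{lemma}\label{geom}
(i) For each closed $F$-subgroup $J\subset P$ the variety $J\backslash P$ is affine. In particular $X\setminus Y$ is a union of prime divisors.

(ii) These divisors generate the effective cone of $X$, and $-K_X$ lies in its interior.

(iii) For any $G$-variety satisfying (a), the open $P$-orbit has connected stabilizers.
\end{lemma}

\pf (i) The group $L(F)$ has no unipotent element other than $1$. So the image $J_L$ of $J$ in $L$ is reductive and $J_L\backslash L$ is affine. The variety $J\backslash P$ is a bundle over it with affine fibre $(J\cap U)\backslash U$.

(ii) Take a $P$-linearized multiple $\mathcal L$ of an effective class, and an irreducible $P$-submodule $V_0\subset H^0(X,\mathcal L)$. Then $U$ acts trivially on $V_0$, and the split centre of $L$ acts by scalars. The group $L$ is generated by its split centre and an anisotropic subgroup $L^1$.

Evaluation at a point $y\in Y(F)$ is a non-zero rational vector of $V_0^*$. It is not $L^1$-unstable, because an unstable rational vector is destabilized by a rational cocharacter \cite{Ke}. Hence a power of $\mathcal L$ has an $L^1U$-invariant section that is a $P$-eigenvector and does not vanish at $y$. Its divisor lies in $X\setminus Y$.

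The vector fields coming from ${\rm Lie}\,P$ are tangent to each boundary divisor $D$. Their top exterior products show that $-K_X-\sum D$ is effective.

(iii) Over $\bar F$ take a Borel subgroup $B\subset P$, a point $y$ of its open orbit, and the stabilizer $P_y$. The preimage of $yB$ in $P_y^0\backslash P$ is irreducible and is a union of open $B$-orbits, so it is one orbit. Its stabilizer is $B_y\cap P_y^0=B_y$. Thus $P_y^0\backslash P\to P_y\backslash P$ has degree one. \eop

Let $\mathcal D$ be the set of prime divisors in $X\setminus Y$, and let $F_D$ be the field of definition of a geometric component of $D$. Put
\[ V=\prod_{D\in\mathcal D}\Res_{F_D/F}\mathbb A^1,\qquad R=\prod_{D\in\mathcal D}\Res_{F_D/F}\mathbb G_m\subset V . \]
For $a=(a_D)\in R(\A)$ let $|a|=\prod|a_D|$ be the product of the idele norms.

Let $N$ be the torus with $\hat N=\Pic\bar X$, and let $\pi:Z\to X$ be a universal torsor with $Z(\A)\neq\emptyset$. By \cite{CS}, $\Pic\bar Z=0$ and $\bar Z$ has only constant units. Hence the algebraic Brauer group of $Z$ consists of constant classes.

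A finite cover of $\bar G$ acts on every line bundle on $\bar X$. So the pairs consisting of an element of $G$ and a lift of it to $Z$ commuting with $N$ form a central extension of $G$ by $N$. We replace $G$ by this group, and then by a further central extension by a torus, so that its derived group $G'$ is simply connected. This does not affect $Y$ or any of our hypotheses.

Now $P$ is transitive on $Z^\circ=\pi^{-1}(Y)$ with connected stabilizers, and $\Pic\bar P=0$. The group $P'=[L,L]U$ is the kernel of the map from $P$ to its maximal torus quotient $P^{\rm tor}$. The group $[L,L]$ is simply connected and anisotropic, so $[P']$ is compact.

For each $D$ choose an equation $s_D\in F_D[Z]$ of one geometric component of $\pi^{-1}(D)$. These define a map $s:Z\to V$ with $Z^\circ=s^{-1}(R)$. Choose a gauge form $\omega$ on $Z$. There are homomorphisms $\chi:P\to R$ and $\kappa:G\to\mathbb G_m$ with
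\[ s(zp)=s(z)\chi(p),\qquad g^*\omega=\kappa(g)\,\omega . \]
We use the same letters for the action of $N$. We normalize this action so that $\kappa\in\hat N$ is the class of $-K_X$ and the norm of $\chi_D$ is the class of $D$. We write $n\to\infty$ when $|\chi_D(n)|\to\infty$ for every $D$. Put $Z_t=s^{-1}(t)$.

\begin{lemma}\label{fibre}
The map $\chi:P\to R$ is surjective with connected kernel. For $t\in R(F)$ the fibre $Z_t$ is a homogeneous space of $P'$, and its geometric stabilizer is connected and has no non-trivial character. If $Z_t(\A)\ne\emptyset$ then $Z_t(F)\neq\emptyset$. Moreover $Z^\circ(F)\ne\emptyset$.
\end{lemma}

\pf Let $S\subset\bar P$ be a stabilizer. The units of $\bar Z^\circ$ modulo constants form the lattice $\hat R$, and $\Pic\bar Z^\circ=0$. Sansuc's exact sequence \cite{San} for $\bar P\to\bar Z^\circ$ therefore reads
\[ 0\to\hat R\to\hat P\to\hat S\to0 . \]
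So $S^{\rm tor}$ embeds in $P^{\rm tor}$ with quotient $R$. Hence $\ker\chi=P'S$, and $S\cap P'$ is the kernel of $S\to S^{\rm tor}$. This gives the first two assertions.

It follows that $\bar Z_t$ has trivial Picard group and only constant units. So algebraic Brauer classes on $Z_t$ are constant, over $F$ and over each completion. By Borovoi's theorem \cite{Bo}, the locally constant algebraic Brauer classes give the only obstruction to the Hasse principle for a homogeneous space with connected stabilizer. Such classes are constant on $Z_t$. On $Z^\circ$ they extend to $Z$, so they are constant there too. \eop

Fix $z_0\in Z^\circ(F)$. Let $S$ and $H$ be its stabilizers in $P$ and in $G$. Put $\mathcal B=\Pic\bar S=\Pic(\bar S\cap\bar P')$, a finite group. Let $E\supset F$ be a finite Galois extension of $\Q$ which splits all these groups and over which the geometric components of $Z\setminus Z^\circ$ are defined. We may enlarge $E$ finitely many times.

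The $S$-torsor $P\to Z^\circ$ attaches to each $b\in\mathcal B$ a class $\hat b\in\Br Z^\circ_E$. This class is pulled back from $Y_E$, because the stabilizers of $z_0$ and $\pi(z_0)$ differ by a central torus. If $b\neq0$ then $\hat b$ is non-zero over $\bar F$, since $\Pic\bar P=0$.

A place $w$ of $F$ is called {\it split} if it lies above a rational prime that splits completely in $E$. For such $w$ we fix an embedding $E\to F_w$. We write $\oo_w$, $\varpi$ and $q=q_w$ for the ring of integers, a uniformizer, and the size of the residue field. Integral models are fixed outside a finite set of places, which is enlarged when necessary.

We call $z_0P(F_w)$ the {\it base orbit}. By Lang's theorem it contains $Z^\circ(\oo_w)=z_0P(\oo_w)$. For a geometric component $\Delta$ of $Z\setminus Z^\circ$, let $O_{w,\Delta}\subset Z(\oo_w)$ be the set where the equation of $\Delta$ has valuation one and the equations of the other components are units. By the Lang-Weil estimate,
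\[ \vol O_{w,\Delta}=q^{-1}(1+O(q^{-1/2})). \]

\begin{lemma}\label{shell}
Let $\mathcal V\subset F[Y]$ be a finite-dimensional subspace containing $1$. There is $c>0$ such that the following hold for almost all split $w$.

(i) The base orbit contains a proportion at least $c$ of each $O_{w,\Delta}$.

(ii) For each non-zero $b\in\mathcal B$ there is a $\Delta$, independent of $w$, such that $e^{2\pi i\inv_w\hat b(z)}$ has mean $O(q^{-1/2})$ on $O_{w,\Delta}$.

(iii) If $h\in\mathcal V\otimes F_w$ is integral and its reduction is not constant, then for some $\Delta$ the function $h\circ\pi$ is non-integral on all but a proportion $O(q^{-1})$ of $O_{w,\Delta}$.
\end{lemma}

\pf The residues of the classes $\hat b$ along $\Delta$ define a finite abelian \'etale cover of a dense open subset of $\Delta$. After enlarging $E$ the cover is geometrically connected. Its Frobenius elements are then equidistributed with error $O(q^{-1/2})$. If $z\in O_{w,\Delta}$ reduces to a point of this open subset, then $\inv_w\hat b(z)$ is the value of the residue on the Frobenius element of that point.

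By Kottwitz \cite{Ko1}, $H^1(F_w,S)$ is dual to $\mathcal B$. So $z$ lies in the base orbit exactly when all $\hat b(z)$ vanish. This proves (i).

Since $\Br\bar X=0$, a non-zero class on $\bar Y$ is ramified along some boundary component. The residue stays non-zero on $\bar Z$, because $\pi$ has connected fibres. This proves (ii).

For (iii), take \'etale coordinates $(u,x')$ on $X$ near a general point of each geometric boundary component, with $u=0$ on the component. Let $\sum_{j\geq1}c_j(x')u^{-j}$ be the polar part of $h$. A function on $X$ without poles is constant, so the linear map sending $h$ to the collection of all its polar parts is injective on $\mathcal V/F$. It remains injective modulo almost all $w$.

Thus, on some component, some $c_j$ is a unit outside a proportion $O(q^{-1})$ of the residue discs. On each remaining disc fix $x'$ and put $u=\varpi\epsilon$, with $\epsilon$ a unit. The terms of least valuation in the polar part are non-integral. Their leading coefficients form a non-zero polynomial of bounded degree in $\epsilon^{-1}$, which vanishes for only $O(1)$ residue classes of $\epsilon$. \eop

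\section{The sum of the gauge measures}

The forms $\omega$ and $\omega/ds$ define the Tamagawa measures $dz$ on $Z(\A)$ and $\mu_t$ on $Z_t(\A)$. Lemma \ref{mob} shows that no convergence factors are needed. For $f\in C_c(Z(\A))$ and $t\in R(\A)$, let $\rho_f(t)$ be the integral of $f$ over the fibre above $t$. Define
\begin{equation}\label{En}
{\rm E}_n(f)=|\kappa(n)|^{-1}\sum_{t\in R(F)}\int f(zn^{-1})\,d\mu_t(z)=|\chi(n)|^{-1}\sum_{t\in R(F)}\rho_f(t\chi(n)^{-1}).
\end{equation}
This is our analogue of the right side of (\ref{SW}).

Let $\rho_v$ be the local density for the characteristic function of $Z(\oo_v)$. Below, $d$ runs over $(R(F_v)\cap V(\oo_v))/R(\oo_v)$. This is the free commutative monoid on the places of the fields $F_D$ above $v$.

\begin{lemma}\label{mob}
For almost all $v$ we have $\rho_v=\sum_d g_v(d)\,1_{dV(\oo_v)}$ on $R(F_v)$, where
\[ g_v(1)=1+O(q^{-2}),\qquad\sum_{d\neq1}|g_v(d)|\,|d|=O(q^{-3/2}). \]
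\end{lemma}

\pf By Lemma \ref{fibre} and Lang's theorem, $P(\oo_v)$ maps onto $R(\oo_v)$. So $\rho_v$ is $R(\oo_v)$-invariant, and
\[ \rho_v(d)=m(d)/\vol(dR(\oo_v)),\qquad m(d)=\vol\{z\in Z(\oo_v):s(z)\in dR(\oo_v)\}. \]
The group $P'$ and its stabilizers are connected and have no characters. Counting their points over the residue field gives $\rho_v(1)=1+O(q^{-2})$.

If $|d|=q^{-1}$, then $d$ corresponds to a geometrically irreducible component of the boundary over $F_v$, and $\rho_v(d)=1+O(q^{-1/2})$. A point with $|d|\leq q^{-2}$ either reduces into a fixed subset of codimension two, or meets the smooth part of the boundary with multiplicity at least two. Hence $\sum_{|d|\leq q^{-2}}m(d)=O(q^{-2})$.

Put $g_v(d)=\sum_{d=d'e}\mu(e)\rho_v(d')$, where $\mu$ is the M\"obius function. If $|d|=q^{-1}$ then $g_v(d)=O(q^{-1/2})$. The terms with $|d|\leq q^{-2}$ contribute
\[ \ll\sum_{|d'e|\leq q^{-2}}m(d')\,|\mu(e)|\,|e|\ll q^{-2}. \]
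\eop

\begin{prop}\label{eis}
For $f\in C_c(Z(\A))$ the numbers ${\rm E}_n(f)$, $n\in N(\A)$, are bounded. They tend to $\int f\,dz$ as $n\to\infty$.
\end{prop}

\pf For a function $\phi$ on $R(\A)$ put $M_a(\phi)=|a|^{-1}\sum_{t\in R(F)}\phi(ta^{-1})$. Suppose first that $\phi\in C_c(V(\A))$. Counting non-zero lattice points in each $F_D$ shows that $M_a(\phi)$ is bounded for $a\in R(\A)$, and that it tends to $\int\phi$ when all $|a_D|\to\infty$.

We may assume that $f$ is the product of a function $f_\Sigma\geq0$ and the characteristic functions of $Z(\oo_v)$ for $v\notin\Sigma$. Here $\Sigma$ is a large finite set of places containing the archimedean ones. Then $\rho_f=\rho_{f_\Sigma}\rho^\Sigma$. By Lemma \ref{mob},
\[ \rho^\Sigma=\sum_d g(d)\prod_{v\notin\Sigma}1_{d_vV(\oo_v)},\qquad \sum_d|g(d)|\,|d|<\infty . \]
Let $\phi\in C_c(V(F_\Sigma))$. The term indexed by $d$ in $M_a(\phi\rho^\Sigma)$ is $O(|g(d)||d|)$, as one sees on replacing $a$ by $ad$. By dominated convergence, $M_a(\phi\rho^\Sigma)$ is bounded and has the expected limit. This proves the proposition when $f_\Sigma$ is supported in $Z^\circ(F_\Sigma)$.

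For general $f_\Sigma$, fix a compact neighbourhood $\Omega$ of $1$ in $P(F_\Sigma)$ and put $f^+(z)=\max_{p\in\Omega}f_\Sigma(zp^{-1})$. Equivariance gives $\rho_{f_\Sigma}(t)\ll\rho_{f^+}(tu)$ for $u\in\chi(\Omega)$, and $\chi(\Omega)$ is a neighbourhood of $1$. Hence
\[ \rho_{f_\Sigma}(t)\ll\int\rho_{f^+}(t')\,1_{\chi(\Omega)^{-1}}(t/t')\,|t'|^{-1}dt' . \]
Applying the bound just proved with $at'$ in place of $a$, we get $M_a(\rho_f)\ll\int f^+$, with a constant independent of $a$ and $f_\Sigma$.

Now write $f_\Sigma$ as the sum of a function supported in $Z^\circ(F_\Sigma)$ and a function supported near the boundary. The boundary is a closed $P$-stable null set. So $\int f^+$ can be made arbitrarily small for the second function. \eop

\section{Theta series}

For a measure $\nu$ on $Z(\A)$ we write $\nu g$ for its image under $z\mapsto zg$. The measure $\theta_n$ of (\ref{theta}) is $P(F)$-invariant. Put
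\[ {\rm I}_n=\int_{[P']}\theta_n\,p\;dp , \]
where $dp$ is the Tamagawa measure, which has total mass one. We compare ${\rm I}_n$ with ${\rm E}_n$ one fibre at a time. For a Brauer class $b$ put $e(b,z)=\exp(2\pi i\sum_v\inv_vb(z_v))$.

\begin{lemma}\label{br}
Let $t\in R(F)$ with $Z_t(\A)\neq\emptyset$. There is a finite subgroup $\mathcal B_t\subset\Br Z_t$ such that, for $f\in C_c(Z_t(\A))$,
\[ \int_{[P']}\sum_{z\in Z_t(F)}f(zp)\,dp=\sum_{b\in\mathcal B_t}\int f(z)\,e(b,z)\,d\mu_t(z). \]
The group $\mathcal B_t$ embeds in $\Br\bar Z_t$, and its image consists of restrictions of classes $\hat b$.
\end{lemma}

\pf This is the computation of \cite{BR}. Unipotent radicals affect none of the invariants in it. By Lemma \ref{fibre} the fibre has a rational point. For $z\in Z_t(F)$ let $S'_z$ be the stabilizer in $P'$. Unfolding, the left side becomes
\[ \sum_{z\in Z_t(F)/P'(F)}\vol[S'_z]\int_{zP'(\A)}f\,d\mu_t . \]

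Let $k$ be the order of the kernel of $H^1(F,S'_z)\to\prod_vH^1(F_v,S'_z)$. The Tamagawa number formula (\cite{San}, \cite{Ko2}, \cite{Ch}) gives $\vol[S'_z]=\#\Pic(S'_z)/k$. By the Hasse principle for $P'$, the adelic orbit of $z$ contains exactly $k$ rational orbits. So each adelic orbit that contains a rational point has weight $\#\Pic(S'_z)$. This number does not depend on $z$, since the groups $S'_z$ are inner forms of each other.

Let $\mathcal B_t$ be the image of $\Pic(S'_z)$ in $\Br Z_t$, for one $z$. An adelic orbit contains a rational point exactly when it is orthogonal to $\mathcal B_t$ (\cite{BR}, \S3; \cite{CX}, \S3). This gives the formula. Finally, the maps $\Pic S'_z\to\Pic\bar S'_z\to\Br\bar Z_t$ are injective, because $\bar S'_z$ has no characters and $\Pic\bar P'=0$. Conjugation in $\bar P$ identifies $\Pic\bar S'_z$ with $\mathcal B$. \eop

\begin{theorem}\label{avg}
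For $f\in C_c(Z(\A))$ the numbers $\theta_n(f)$, $n\in N(\A)$, are bounded. Moreover ${\rm I}_n(f)\to\int f\,dz$ as $n\to\infty$.
\end{theorem}

\pf By Lemma \ref{br}, ${\rm I}_n\leq\#\mathcal B\cdot{\rm E}_n$. Choose $f^+\in C_c(Z(\A))$ with $f^+(zp)\geq|f(z)|$ for all $p$ in a compact set that maps onto $[P']$. Then $|\theta_n(f)|\leq{\rm I}_n(f^+)$, which is bounded by Proposition \ref{eis}.

Now let $f$ be a product of local functions. The terms with $b=0$ in Lemma \ref{br} add up to ${\rm E}_n(f)$. Fix a non-zero $b\in\mathcal B$, and consider the terms whose class $b_t\in\mathcal B_t$ agrees with $\hat b$ over $\bar F$. Each term is a product of local integrals.

At a split place $w$ the classes $b_t$ and $\hat b$ differ by an algebraic class on the fibre, hence by a constant. The function $\inv_w\hat b$ is invariant under $N(F_w)$ and $P(F_w)$. So for almost all split $w$ the local density twisted by $\hat b$ is $R(\oo_w)$-invariant. By Lemma \ref{shell}(ii), its absolute value is at most the untwisted density of
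\[ 1_{Z(\oo_w)}-\tfrac12\,1_{O_{w,\Delta}} . \]
Use this bound for $w$ in a finite set $\Sigma'$ of large split places, and the trivial bound at all other places. By Proposition \ref{eis}, the terms in question have total size at most
\[ C\prod_{w\in\Sigma'}\Big(1-\frac1{4q_w}\Big)+o(1), \]
where $C$ does not depend on $\Sigma'$. The product tends to zero as $\Sigma'$ grows. \eop

\section{Orbits of the parabolic subgroup}

We say that a positive Radon measure $\nu$ on $Z(\A)$ is {\it of Siegel type} if it is $P(F)$-invariant and
\begin{equation}\label{ST}
\int_{[P']}\nu p\;dp=dz .
\end{equation}
By Theorem \ref{avg}, every sequence $n\to\infty$ has a subsequence along which $\theta_n$ converges vaguely, and the limit is of Siegel type. The purpose of this section is Theorem \ref{nc}.

\begin{lemma}\label{bessel}
Let $O_w$ be independent events in a probability space, with probabilities $p_w\in(0,1)$. For a bounded random variable $\Psi$,
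\[ \sum_w p_w\,|{\mathbb E}(\Psi\,|\,O_w)-{\mathbb E}\Psi|^2<\infty . \]
\end{lemma}

\pf Apply Bessel's inequality to the orthogonal functions $1_{O_w}-p_w$. \eop

This is the principle behind the dual Tur\'an-Kubilius inequality.

Let $P(\A)^1$ be the subgroup on which all $F$-characters of $P$ have absolute value one. It preserves $dz$, and $P(F)\backslash P(\A)^1$ is compact. We shall use the following consequence of the exact sequence $1\to S^{\rm tor}\to P^{\rm tor}\to R\to1$.

\medskip
\noindent $(*)$ Let $p\in P(\A)$ satisfy $|\chi_D(p)|=1$ for all $D$. Let $u$ be an archimedean place and $z\in Z^\circ(F_u)$. Then some $p_u\in P(F_u)$ fixing $z$ satisfies $p_up\in P(\A)^1$.
\medskip

\noindent Indeed, the stabilizer of $z$ maps onto an open subgroup of $S^{\rm tor}(F_u)$, and this subgroup realizes all possible absolute values of the $F$-characters of $S^{\rm tor}$.

For every $v$ the set $Z^\circ(F_v)$ is a finite union of open $P(F_v)$-orbits. For almost every $z\in Z(\A)$ we can therefore define $\eta(z)=(\eta_v)$, the sequence of the orbits of its components. Given $\eta$, the conditional measure $dz_\eta$ is a restricted product of multiples of $|\omega|_v$ on the $\eta_v$. The following proposition is of the same kind as the ergodicity theorem for the adeles in \cite{Ne}.

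\begin{prop}\label{erg}
A bounded measurable $P(\A)^1$-invariant function $\Psi$ on $Z(\A)$ is almost everywhere a function of $\eta(z)$.
\end{prop}

\pf At a split place, a point of $Z(\oo_w)$ lies outside the base orbit with probability $O(q^{-1})$. So, for almost every $\eta$, the split places where $\eta_w$ is not the base orbit satisfy $\sum q_w^{-1}<\infty$. Fix such an $\eta$.

Let $\Sigma$ be a large finite set of places. Let $\Psi_\Sigma(z_\Sigma)$ be the mean of $\Psi$ over $\prod_{v\notin\Sigma}(\eta_v\cap Z(\oo_v))$. Define
\[ \ell_\Sigma(z)=\Big(\sum_{v\in\Sigma}\log|{\rm N}_{F_D/F}\,s_D(z_v)|_v\Big)_{D}\in\R^{\mathcal D}. \]
By $(*)$, the group $P(F_\Sigma)\cap P(\A)^1$ is transitive on the fibres of $\ell_\Sigma$ in $\prod_{v\in\Sigma}\eta_v$. So $\Psi_\Sigma=\psi_\Sigma\circ\ell_\Sigma$ for a bounded function $\psi_\Sigma$.

Let $w\notin\Sigma$ be split, with $\eta_w$ the base orbit. On $Z^\circ(\oo_w)$, which has conditional probability $1-O(q^{-1})$, we have $\ell_{\{w\}}=0$. Therefore $\psi_{\Sigma\cup\{w\}}=\psi_\Sigma+O(q^{-1})$. If $\Delta$ lies over $D$, then $\ell_{\{w\}}=-(\log q)e_D$ on $O_{w,\Delta}$, where $e_D$ is the basis vector. By Lemma \ref{shell}(i), this event has conditional probability $\gg q^{-1}$.

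Let $\varphi$ be the convolution of $\psi_\Sigma$ with a compactly supported continuous function. It is uniformly continuous, and each value $\varphi(x)$ is the integral of $\Psi_\Sigma$ against an integrable function of $z_\Sigma$. Lemma \ref{bessel} gives, for every $x$,
\begin{equation}\label{sq}
\sum_w q_w^{-1}\,|\varphi(x-(\log q_w)e_D)-\varphi(x)|^2<\infty ,
\end{equation}
the sum being over split places.

Fix $x$, $u\in\R$ and $\epsilon,\delta\in(0,1)$. Call $w$ good if the differences in (\ref{sq}) at both $x$ and $x+ue_D$ are less than $\epsilon$. The other split places satisfy $\sum q_w^{-1}<\infty$. By Chebotarev's theorem, the split places with $\log q_w\in[j,j+\delta]$ have $\sum q_w^{-1}\gg1/j$ for large integers $j$. The same holds for $[j+u,j+u+\delta]$. Since $\sum1/j$ diverges, for some $j$ both intervals come from good places. Letting $\epsilon$ and $\delta$ tend to zero gives $\varphi(x+ue_D)=\varphi(x)$.

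Thus every $\psi_\Sigma$ is constant. By the martingale convergence theorem, $\Psi$ is constant $dz_\eta$-almost everywhere. \eop

We shall use the following standard fact twice. Let an invariant measure on a product $Z(\A)\times\mathcal Y$ have marginal at most $C\,dz$, for a group preserving $dz$. Then it is of the form $\int\delta_z\otimes\sigma_z\,dz$ with finite measures $\sigma_z$. The map $z\mapsto\sigma_z$ can be taken strictly equivariant on an invariant conull set (\cite{Zi}, Proposition B.5). In particular, $\sigma_z$ is invariant under the stabilizer of $z$.

\begin{theorem}\label{nc}
Let $\nu$ be of Siegel type, $v$ a place of $F$, and $W$ a proper closed $F$-subvariety of $X$. Then $\nu\{z:\pi(z_v)\in W\}=0$.
\end{theorem}

\pf Suppose not, and take an irreducible counterexample $W$ of least dimension. It meets $Y$, by (\ref{ST}) and the $P$-stability of the boundary. So its stabilizer $J$ in $P$ is a proper subgroup. By Lemma \ref{geom}, $A=J\backslash P$ is affine, of positive dimension. Embed it equivariantly as a closed subvariety of a representation of $P$.

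By minimality, the intersection of two distinct translates $W\gamma$, $\gamma\in P(F)$, carries no mass. So for $\nu$-almost every $z$ with $\pi(z_v)\in\bigcup W\gamma$, the condition $\pi(z_v)\in W\gamma$ determines a point $a(z)=J\gamma\in A(F)$. Let $m_0$ be the image of this part of $\nu$ under $z\mapsto(z,a(z))$. It is $P(F)$-invariant. Put
\[ m=\int_{P(F)\backslash P(\A)^1}m_0\,p\;dp , \]
with $dp$ of mass one. This is a non-zero $P(\A)^1$-invariant measure on $Z(\A)\times A(\A)$. By (\ref{ST}) its marginal is at most $dz$. Let $\sigma_z$ be the fibre measures.

Let $w$ be split and let $z_w=z_0p$ lie in the base orbit. By $(*)$, the projection of $\sigma_z$ to $A(F_w)$ is invariant under the stabilizer $p^{-1}S(F_w)p$. A finite measure on a vector space over $F_w$ that is invariant under an algebraic one-parameter group, additive or multiplicative, is carried by the fixed vectors. The group $S$ is connected and split over $F_w$, so it is generated by such subgroups. Hence, for $m$-almost every $(z,a)$, the point
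\[ a'_w=a_wp^{-1} \]
is fixed by $S$ and does not depend on the choice of $p$.

Let $a'=(a'_w)$, indexed by the split places at which $z_w$ is in the base orbit. It is a $P(\A)^1$-invariant function of $(z,a)$. By Proposition \ref{erg}, its distribution under $\sigma_z$ depends only on $\eta(z)$. So $a'$ and $z$ are independent once $\eta$ is given. We may therefore fix $\eta$ and $a'$ with the following two properties. The places $w$ indexing $a'$ satisfy $\sum q_w^{-1}=\infty$. For $dz_\eta$-almost every $z$, the point $a_w=a'_wp$ is integral for all but finitely many of these $w$.

We claim that, for large $w$, the point $a_w$ is non-integral with probability $\gg q^{-1}$ as $z_w$ ranges over $\eta_w\cap Z(\oo_w)$. If $a'_w$ is not integral, then $a_w$ is not integral for any $z_w\in z_0P(\oo_w)$.

Suppose that $a'_w$ is integral. The preimage of $N$ in $P$ is central and lies in $J$, so it acts trivially on $A$. Hence $z_0p\mapsto a'_wp$ descends to a morphism $Y\to A$ over $F_w$. Its coordinates are matrix coefficients, so they lie in $\mathcal V\otimes F_w$ for a fixed finite-dimensional space $\mathcal V\subset F[Y]$. The reduction of $P$ is transitive on the reduction of $A$, so some coordinate has non-constant reduction. The claim follows from Lemma \ref{shell}(i) and (iii).

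The components $z_w$ are independent. By the Borel-Cantelli lemma, $a_w$ is almost surely non-integral for infinitely many $w$. This is a contradiction. \eop

\section{The Siegel-Weil formula}

In this section we prove a uniqueness theorem, which is analogous to Theorem 7.2 of \cite{GZ}. Until Theorem \ref{main}, $\nu$ is a $G(F)$-invariant measure of Siegel type.

\begin{lemma}\label{red}
(i) For $f\in C_c(Z(\A))$ there is $C_f$ with $|\nu g(f)|\leq C_f|\kappa(g)|^{-1}$ for all $g\in G(\A)$.

(ii) There is $C$ with $\int_{[G']}\nu g\,dg\leq C\,dz$.
\end{lemma}

\pf (i) Let $\Omega\subset P'(\A)$ be a relatively compact fundamental domain for $P'(F)$. By reduction theory, $g=\gamma ak$. Here $\gamma\in G(F)$, the element $a$ lies in the positive chamber of the split centre of $L$, and $k$ lies in a fixed compact set. The sets $a^{-1}\Omega a$ stay in a fixed compact set. So there is $f^+\in C_c(Z(\A))$, independent of $g$, with $|\nu g(f)|\leq\nu pa(f^+)$ for all $p\in\Omega$. Integrating over $\Omega$ and using (\ref{ST}) gives the bound $|\kappa(a)|^{-1}\int f^+dz$.

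(ii) Bound the integral by the integral over a Siegel set in $G'(\A)$, and integrate first along $P'(\A)$. Then use (\ref{ST}), the $G'(\A)$-invariance of $dz$, and the finiteness of the volume of the Siegel set. \eop

Let $H^u$ be the subgroup of $H$ generated by its unipotent elements over $\bar F$. Let $G_1$ be the smallest normal subgroup of $G'$ containing $H^u$. It is defined over $F$, and $G'=G_1\times M$ for a simply connected $F$-group $M$.

We use the theorem of Ratner \cite{Ra} and Margulis-Tomanov \cite{MT}, in the arithmetic form given by Tomanov \cite{To}. Let ${\bf G}$ be a $\Q$-group, $\Gamma$ an $\{\infty,p\}$-arithmetic lattice in ${\bf G}(\R\times\Q_p)$, and $H^+$ a subgroup generated by one-parameter unipotent subgroups. Then every $H^+$-invariant ergodic probability measure on $\Gamma\backslash{\bf G}(\R\times\Q_p)$ is the $g^{-1}J'g$-invariant measure on a closed set $\Gamma\backslash\Gamma J'g$. Here $J'$ has finite index in $J(\R\times\Q_p)$ for a connected $\Q$-subgroup $J$, and $gH^+g^{-1}\subset J'$.

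\begin{prop}\label{rat}
The measure $\nu$ is $G_1(\A)$-invariant.
\end{prop}

\pf Define a measure $m$ on $Z(\A)\times[G']$ by
\[ m(f\otimes\phi)=\int_{[G']}\nu g(f)\,\phi(g)\,dg . \]
It is invariant under the diagonal action of $G'(\A)$. By Lemma \ref{red}(ii) it has fibre measures $\sigma_z$ on $[G']$.

Fix a split place $w$ above $p$, so that $F_w=\Q_p$, and put ${\bf G}=\Res_{F/\Q}G'$. For $x\in X^\circ$ let $H^u_x$ be the conjugate of $H^u$ that fixes $x$. Regard $G'$ as the factor of ${\bf G}_F$ belonging to the identity embedding of $F$. For a connected $\Q$-subgroup $J\subset{\bf G}$ put
\[ W_J=\{x\in X^\circ:H^u_x\subset J_F\}. \]
This is a closed $F$-subvariety of $X^\circ$. If $W_J=X^\circ$, then $J_F\supset G_1$, and so $J\supset\Res_{F/\Q}G_1$.

Let $\mathcal W$ be the union of the sets $W_J(F_w)$ over the countably many $J$ that do not contain $\Res_{F/\Q}G_1$. It is $G'(F)$-stable. By Theorem \ref{nc},
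\begin{equation}\label{null}
m\{(z,g):\pi(z_w)g_w^{-1}\in\mathcal W\}=0 .
\end{equation}

Suppose that $z_w$ lies in the base orbit. Its stabilizer is then split over $F_w$. So the group $H^+$ generated by its one-parameter unipotent subgroups is Zariski dense in $H^u_{\pi(z_w)}$. The measure $\sigma_z$ is $H^+$-invariant.

Project $\sigma_z$ to $[G']/K$, where $K$ is a compact open subgroup at the finite places not above $p$. By strong approximation this space is of the form $\Gamma\backslash{\bf G}(\R\times\Q_p)$. If an ergodic component belongs to the group $J$, every $g$ in its support $\Gamma J'g_0$ has a representative with $\pi(z_w)g_w^{-1}\in W_J$. By (\ref{null}), for almost every $z$, almost every component has $J\supset\Res_{F/\Q}G_1$. The group $G_1(F_w)$ has no proper subgroup of finite index. As $K$ is arbitrary, $\sigma_z$ is $G_1(F_w)$-invariant.

The lift of $\sigma_z$ to $G'(\A)$ is then left invariant under both $G_1(F)$ and the direct factor $G_1(F_w)$. By strong approximation it is invariant under $G_1(\A)$. Almost every $z$ lies in the base orbit at some split place, so this holds for almost every $z$. Hence the continuous function $g\mapsto\nu g(f)$ is $G_1(\A)$-invariant. \eop

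Condition (b) says that $M=1$. Under (a) there may be further factors, which we treat by Hecke operators.

\begin{prop}\label{hecke}
If (a) holds, then $\nu$ is $M(\A)$-invariant.
\end{prop}

\pf We first choose coordinates over $E$. Let $B$ be a Borel subgroup with unipotent radical $U_B$, and let $Z^B\subset Z_E$ be its open orbit. The stabilizers are connected, so their image in a maximal torus of $B$ has a complementary subtorus $T$. We obtain a $T$-equivariant map $t:Z^B\to T$ whose fibres are the $U_B$-orbits.

Let $M_1,\dots,M_k$ be the simple factors of $M_E$. The image of $H^0$ in the adjoint group of $M_i$ is a torus, and it has an open orbit on the flag variety. Hence $M_i=SL_2$, and this torus is maximal. Its Lie algebra is an $H$-fixed line in $\mathfrak{sl}_2$. This gives an equivariant map from $X^\circ_E$ onto the non-degenerate binary quadratic forms up to scalars.

On $Z^B$ write this form as $(x-\xi_i)^2-\delta_i$. Then $\xi_i$ is regular and $\delta_i$ is a unit. Let $\alpha_i$ be the positive root of $M_i$. The root group of $\alpha_i$ translates $\xi_i$, and the other root groups fix it. The torus multiplies $\xi_i$ and $\delta_i$ by $\alpha_i^{-1}$ and $\alpha_i^{-2}$. The fibres of $(t,\xi):Z^B\to T\times\mathbb A^k$ are the orbits of $U_B\cap G_1$.

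Fix an $F$-simple factor $M_0$ of $M$, and let $M_1$ be one of its factors over $E$. The function $1/\delta_1$ is regular and non-constant on $X^\circ_E$. So it has a pole along a $G$-stable prime divisor of $X_E$. Let $\Delta$ be the preimage of this divisor in $Z_E$.

For each $i$, the image of $\Delta$ in the projective plane of binary forms has $SL_2$-stable closure. It is therefore not contained in the line where the leading coefficient vanishes. So all $\xi_i$ and $\delta_i$ are regular along $\Delta$. Let $\lambda$ be the cocharacter of $T$ given by the order of $t$ along $\Delta$. Then
\[ \langle\alpha_i,\lambda\rangle\leq0\ \hbox{ for all }i,\qquad\langle\alpha_1,\lambda\rangle<0 . \]

Let $\phi\in C_c([M])$ be invariant under a compact open subgroup at the finite places. Assume that it is a product of functions on the $F$-simple factors, and that the function on $[M_0]$ has integral zero. By Proposition \ref{rat} and Lemma \ref{red}(ii),
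\[ \int_{[M]}\phi(g)\,\nu g\;dg=\Psi\,dz \]
with $\Psi$ bounded. The function $\Psi$ is invariant under $G_1(\A)$, and under $M(\oo_w)$ for almost all $w$. It suffices to show that $\Psi=0$, for then $g\mapsto\nu g(f)$ is $M_0(\A)$-invariant on $[M]$.

Let $f\in C_c(Z(\A))$ be a product of local functions, and let $w$ be a large split place. Put $a=\lambda(\varpi)$. Let $O_w\subset Z(\oo_w)$ be the set of points that meet $\Delta$ with multiplicity one and meet no other component of $Z_E\setminus Z^B$. Put
\[ I_w=(\vol O_w)^{-1}\int_{z_w\in O_w}f\Psi\,dz . \]
As a function of $z_w$, $\Psi$ depends only on $t$ and on $\xi$ modulo $\oo_w^k$. Both $O_w$ and $Z^B(\oo_w)a$ are $T(\oo_w)$-stable subsets of
\[ \{z_w:\ t\in aT(\oo_w),\ \xi\in\oo_w^k\}. \]
So $\Psi$ has the same mean over these two sets. Therefore
\[ I_w=\int f(z)\Psi(za)\,dz+O(q^{-1})=\int_{[M]}\phi(g)\Phi_w(g)\,dg+O(q^{-1}), \]
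where $\Phi_w(g)=|\kappa(a)|^{-1}\,\nu ga^{-1}(f)$.

By Lemma \ref{red}(i), $|\Phi_w|\leq C_f$. The function $\Phi_w$ is right invariant under $a^{-1}M(\oo_w)a$. Since $\langle\alpha_1,\lambda\rangle\neq0$, this group contains the subgroup $K_w\cong\varpi^{-1}\oo_w$ of one of the two root groups of $M_1$. So we may replace $\phi$ by its average $\phi_w$ over $K_w$.

Matrix coefficients of $L^2([M_0])$ orthogonal to the constants tend to zero at infinity in $M_0(\A)$. This is the adelic mixing theorem for simply connected almost simple groups (\cite{GMO}, \cite{GO}). Only a proportion $q^{-1}$ of $K_w$ is integral, so $\|\phi_w\|_2\to0$. Hence $I_w\to0$.

On the other hand $\sum\vol O_w=\infty$. By Lemma \ref{bessel}, $I_w\to\int f\Psi\,dz$ along a subsequence. So $\Psi=0$. \eop

\begin{theorem}\label{unique}
Assume (a) or (b). The only $G(F)$-invariant measure of Siegel type is $dz$.
\end{theorem}

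\pf By Propositions \ref{rat} and \ref{hecke}, such a measure is invariant under $G'(\A)$, which contains $P'(\A)$. Now apply (\ref{ST}). \eop

We can now prove the main formula.

\begin{theorem}\label{main}
Assume (a) or (b). For every $f\in C_c(Z(\A))$, $\theta_n(f)\to\int f\,dz$ as $n\to\infty$.
\end{theorem}

\pf Let $\nu$ be the limit of $\theta_n$ along a sequence $n\to\infty$. It is of Siegel type. Let $W$ be a proper closed subvariety of $X$. The terms of (\ref{theta}) with $\pi(z)\in W$ form a measure supported on the closed set $\{\pi(z_v)\in W\}$. By Theorem \ref{nc} this measure tends to zero.

For $\gamma\in G(F)$, the measure $\theta_n\gamma$ is the sum (\ref{theta}) taken over $Z^\circ\gamma$. It differs from $\theta_n$ by the terms above $Y\setminus Y\gamma$, and by the $\gamma$-translates of the terms above $Y\setminus Y\gamma^{-1}$. So $\nu\gamma=\nu$. By Theorem \ref{unique}, $\nu=dz$. \eop

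\section{Corollaries of the Siegel-Weil formula}

We use the following facts from descent theory \cite{CS}. Up to isomorphism there are finitely many universal torsors $\pi_i:Z_i\to X$ with adelic points. The set $X(F)$ is the disjoint union of the sets $Z_i(F)/N(F)$. The sets $\pi_iZ_i(\A)$ are open and closed in $X(\A)$. Their union is the Brauer-Manin set for the algebraic Brauer group, which is $X(\A)^{\Br}$ because $\Br\bar X=0$.

Each point of this union lies in exactly $k(N)$ of these sets, where $k(N)$ is the order of the kernel of $H^1(F,N)\to\prod_vH^1(F_v,N)$. By Ono's theorem \cite{On}, the Tamagawa number of $N$ is $\beta(X)/k(N)$.

\medskip
\noindent{\it Proof of Theorem \ref{manin}. } Let $Z$ be one of the $Z_i$. Dividing $\omega$ by an invariant form on $N$ attaches to each point of $Z$ a non-zero vector of $K_X$. For $z\in Z(\A)$ let $\|z\|$ be the product of the local norms of these vectors. Then
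\[ \|zn\|=|\kappa(n)|\,\|z\|,\qquad\|z\|=\hgt(\pi z)\ \hbox{ for }z\in Z(F),\qquad dz=\|z\|\,d\tau\,dn , \]
where $dn$ is the Tamagawa measure of $N$. In the last identity the convergence factors of $\tau$ and of $dn$ cancel.

Choose $\phi\geq0$ in $C_c(Z(\A))$ with $\int_{N(\A)}\phi(zn)\,dn=1$ for all $z$. Let $f\in C(X(\A))$ and $h\in C_c(\R)$. For $u\in\R$ put
\[ f_u(z)=\phi(z)\,f(\pi z)\,h(\log\|z\|+u). \]
This is a continuous family of test functions, and it vanishes for $u$ outside a compact set. Unfolding gives, with $u(n)=\log(|\kappa(n)|/T)$,
\begin{equation}\label{unf}
\sum_{z\in Z^\circ(F)/N(F)}f(\pi z)\,h\Big(\log\frac{\hgt(\pi z)}{T}\Big)=T\int_{[N]}e^{u(n)}\,\theta_n(f_{u(n)})\,dn .
\end{equation}

By the product formula, the integrand vanishes unless every $\log|\chi_D(n)|$ is at least a fixed constant. By Lemma \ref{geom}(ii), the image under $u$ of $dn$ on this region is
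\[ \frac{\beta(X)}{k(N)}\,\alpha(X)\,(\log T)^{r-1}(1+o(1))\,du , \]
uniformly for bounded $u$. An ample curve class is positive on every $D$. So the part of the region where some $\log|\chi_D(n)|$ is less than $\sqrt{\log T}$ has measure $o((\log T)^{r-1})$.

On that part the integrand is bounded, by Theorem \ref{avg}. On the rest we apply Theorem \ref{main}. Since
\[ \int e^u\!\int f_u\,dz\,du=\int e^uh(u)\,du\int_{\pi Z(\A)}f\,d\tau , \]
summing (\ref{unf}) over the torsors gives
\[ \lim_{T\to\infty}\frac1{T(\log T)^{r-1}}\sum_{y\in Y(F)}f(y)\,h\Big(\log\frac{\hgt(y)}T\Big)=\alpha(X)\beta(X)\int_{X(\A)^{\Br}}f\,d\tau\int e^uh(u)\,du . \]
Let $h$ approximate the characteristic function of $(-1,0]$, and add the results for $T,T/e,T/e^2,\dots$. The height is bounded below on $Y(F)$ by Lemma \ref{geom}(ii). We obtain (\ref{MP}) and the equidistribution for $Y$.

By Theorem \ref{nc}, the terms of $\theta_n$ above a proper closed subset of $Y$ tend to zero. So (\ref{unf}) shows that such a subset has $o(T(\log T)^{r-1})$ points of height at most $T$. Finally, $X^\circ$ is covered by finitely many translates $Y\gamma$ with $\gamma\in G(F)$, and the same statement holds for each of them. Hence every proper closed subset of $X^\circ$ is negligible. \eop

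Without the conditions (a) and (b), we still obtain the predicted order of magnitude.

\begin{cor}
Let $X$ be any variety of connected type. For large $T$,
\[ \#\{x\in X^\circ(F):\hgt(x)\leq T\}\asymp T(\log T)^{r-1}. \]
Every proper closed subset of $X^\circ$ contributes $o(T(\log T)^{r-1})$.
\end{cor}

\pf The upper bound and the last assertion follow from (\ref{unf}) and Theorems \ref{avg} and \ref{nc}, as above. For the lower bound, take a non-zero $f_1\geq0$ in $C_c(Z(\A))$. As in the proof of Theorem \ref{avg}, choose $f_1^+$ with $\theta_n(f_1^+)\geq{\rm I}_n(f_1)$. The right side tends to $\int f_1\,dz>0$. In (\ref{unf}) take $f=1$, take $\phi$ positive on the support of $f_1^+$, and take $h\geq0$ so large that $f_u\geq f_1^+$ for $|u|\leq1$. \eop

\end{document}
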